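\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Tu}{\mathcal{T}}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sd}{\triangle}
\DeclareMathOperator{\dv}{div}

\title{Min-max minimal hypersurfaces with\\ non-minimising tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that min-max minimal hypersurfaces need not be locally area minimising: every closed eight-manifold carries a smooth metric whose width is attained by a hypersurface with any prescribed number of non-minimising tangent cones.
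\end{abstract}

\section{Introduction}

Knowing which singularities a variational method can produce is the first step towards perturbing them away. The min-max theory of Almgren, Pitts \cite{P81} and Schoen-Simon \cite{ScS81} gives a minimal hypersurface in every closed Riemannian manifold $M^{n+1}$, with a singular set of dimension at most $n-7$. This is the same bound as for area minimisers, but it is derived from stability, so the tangent cones are a priori only stable. The distinction is already present in $\R^8$. The minimal cones over $S^3\times S^3$ and $S^2\times S^4$ minimise area. The cone over $S^1\times S^5$ is stable and minimises area on one side, but not on the other \cite{BDG69,Si74,L87}.

Several results show that min-max hypersurfaces are better than merely stable. Chodosh-Liokumovich-Spolaor \cite{CLS22} proved that the width of an eight-manifold is attained by a hypersurface whose tangent cones, with at most one exception, minimise area on at least one side. When the Ricci curvature is positive, Bellettini and Marshall-Stevens \cite{BMS} proved that the hypersurface given by one-parameter Allen-Cahn min-max is area minimising near each isolated singularity, which excludes the cone over $S^1\times S^5$. For generic metrics in dimension eight there are no singularities at all, by Li-Wang \cite{LW}.

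These results leave the basic question open; compare the discussions in \cite{CLS22,BMS}. For an arbitrary smooth metric, must the tangent cones of a min-max hypersurface minimise area, at least outside a bounded number of points?

We show that the answer is no. The cone over $S^1\times S^5$ can occur at as many points as we like, and no choice of minimising sequence of sweepouts avoids it.

The mechanism is as follows. Suppose that $\Sigma$ has such a singularity, with the minimising side facing down. Above $\Sigma$, area can be lowered by growing a bump out of the singular point. If instead $\Sigma$ is pushed down by an amount $t$, the singularity is replaced by a smooth leaf of the Hardt-Simon foliation \cite{HS85} at scale $t^{1/3}$. Growing the bump then requires crossing a barrier of height about $t^{7/3}$. If $\Sigma$ is unstable, pushing down saves about $t^2$, which pays for the barrier and lets a sweepout bypass $\Sigma$. We therefore need a saving which is positive, but only a small multiple of $t^{7/3}$.

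To obtain this fractional power in a smooth metric we add one more singular point. The Hardt-Simon leaves approach their cones like $r^{-2}+br^{-3}$, and the coefficient $b$ produces a term of order $t^{7/3}$ in the area. For the Simons cone the importance of this coefficient was recognised by Sz\'ekelyhidi \cite{Sz20}, in his work on cylindrical tangent cones. We prove that $b<0$ on the minimising side of the cone over $S^1\times S^5$, while $b>0$ on one side of the cone over $S^2\times S^4$, and we tune the metric so that the contributions almost cancel. A calibration argument shows that an efficient sweepout which comes near the leaves below $\Sigma$ cannot get past $\Sigma$ without passing close to it. Stretching the metric across these leaves forces every efficient sweepout to come near them.

Long necks were used to control min-max hypersurfaces by Song \cite{So23}, and degenerate stable hypersurfaces were used by Wang-Zhou \cite{WZ22} to produce min-max with higher multiplicity. The proof below needs no min-max regularity theory.

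\section{Statement of results}

Let $(M,g)$ be a closed connected Riemannian eight-manifold. Sets of finite perimeter are taken modulo null sets and given the $L^1$ topology. We write $P(\Om)$ for the perimeter, $\de\Om$ for the reduced boundary and $\nu$ for its outer unit normal.

A \emph{sweepout} is a continuous path $\{\Om(\theta)\}_{\theta\in[0,1]}$ of such sets with $\Om(1)=M\sm\Om(0)$, and the \emph{width} is
$$W(M,g)=\inf_{\text{sweepouts}}\ \sup_\theta P(\Om(\theta)).$$
One often requires in addition that $\Om(0)=\emptyset$, as in \cite{CLS22}. Our results hold with either convention. A sequence of sweepouts $\Om_j$ is \emph{minimising} if $\sup_\theta P(\Om_j(\theta))\to W$. Its \emph{critical set} consists of all varifolds of mass $W$ which are subsequential limits of $|\de\Om_j(\theta_j)|$ for some $\theta_j$. A sweepout is \emph{optimal} if the corresponding constant sequence is minimising. Min-max theory finds its minimal hypersurfaces in these critical sets.

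For positive integers $p,q$ with $p+q=6$, write $\R^8=\R^{p+1}\times\R^{q+1}$ and let $x,y$ be the norms of the two components. Put
$$\kappa=\sqrt{p/q},\qquad C^{p,q}=\{x=\kappa y\},\qquad E^{p,q}=\{x>\kappa y\}.$$
We use the following classical fact; see also \cite{L87} and the introduction of \cite{CLS22}.

\begin{theorem}[Sim\~oes \cite{Si74}]\label{simoes}
The minimal cone $C^{1,5}$ is not area minimising: some compactly supported modification of $E^{1,5}$ lowers its perimeter.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a closed connected smooth eight-manifold and let $k\geq1$. There are a smooth metric $g$ on $M$ and a closed connected minimal hypersurface $\Sigma\subset(M,g)$, smoothly embedded and stable away from $k+1$ points $o_0,\dots,o_k$, such that:
\begin{itemize}
\item $g$ is flat near each $o_i$, and $\Sigma$ coincides with $C^{4,2}$ near $o_0$ and with the non-minimising cone $C^{1,5}$ near each of $o_1,\dots,o_k$;
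\item $W(M,g)=\h^7(\Sigma)$, and the multiplicity one varifold $|\Sigma|$ lies in the critical set of every minimising sequence of sweepouts;
\item there is an optimal sweepout from $\emptyset$ to $M$ whose critical set is exactly $\{|\Sigma|\}$.
\end{itemize}
\end{theorem}

\begin{remark}
Thus $|\Sigma|$ is the unique varifold common to all critical sets. We do not exclude that an unrelated minimal hypersurface happens to have the same area. The construction is specific to dimension eight, the first in which singularities occur.
\end{remark}

For comparison, here is the eight-dimensional case of the result of Chodosh-Liokumovich-Spolaor.

\begin{theorem}[\cite{CLS22}]\label{cls}
The width of a closed Riemannian eight-manifold, defined by sweepouts from $\emptyset$ to $M$, is attained by a min-max hypersurface for which
$$index+\#\{\text{singular points whose tangent cone minimises on neither side}\}\leq1.$$
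\end{theorem}

Our example shows that the words ``on neither side'' cannot be weakened, even if the right hand side is increased.

\begin{cor}\label{cor}
For every $k\geq 1$ there are a smooth metric on $S^8$ and an optimal sweepout such that every varifold in its critical set has index zero and has at least $k$ points in no neighbourhood of which it minimises area.
\end{cor}

\begin{remark}
It is conjectured in \cite{CLS22} that a regular stable cone which minimises on neither side, if there is one, can also arise from min-max. Our argument uses the foliation on the minimising side and does not address that conjecture.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
Take the metric and optimal sweepout of Theorem \ref{main}. By Theorem \ref{simoes} and scaling, $\Sigma$ is not minimising in any ball about $o_1,\dots,o_k$.
\end{proof}

\section{Supporting results}

We write $|\Om|$ for volume. Small sets in a closed manifold satisfy the Euclidean isoperimetric inequality with almost the same constant \cite{BM82}. In particular every closed Riemannian eight-manifold has a number $v_0>0$ with
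\begin{equation}\label{iso}
P(\Om)\geq3|\Om|^{7/8}\qquad\text{whenever }|\Om|\leq v_0,
\end{equation}
and $v_0$ may be chosen uniformly on compact families of metrics. The next lemma is the standard truncation argument for removing tentacles.

\begin{lemma}\label{cut}
Let $d$ be the distance to a nonempty closed set, let $\ell>0$, and let $\Om$ have finite perimeter. Suppose that $|\Om\cap\{d<\ell\}|\leq\min\{v_0,(\ell/16)^8\}$. Then for some $a\in(\ell/2,\ell)$,
\begin{align}
P(\Om;\{d<a\})&\geq\h^7(\Om\cap\{d=a\})+|\Om\cap\{d<a\}|^{7/8},\label{cut1}\\
P(\Om\sm\{d<a\})&\leq P(\Om)-|\Om\cap\{d<a\}|^{7/8}.\label{cut2}
\end{align}
\end{lemma}

\begin{proof}
Represent $\Om$ by its points of density one and let $m(a)=|\Om\cap\{d<a\}|$. For almost every $a>0$ we have $m'(a)=\h^7(\Om\cap\{d=a\})$ and
\begin{align*}
P(\Om\cap\{d<a\})&=P(\Om;\{d<a\})+m'(a),\\
P(\Om\sm\{d<a\})&=P(\Om)-P(\Om;\{d<a\})+m'(a).
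\end{align*}
Some such $a\in(\ell/2,\ell)$ has $m'(a)\leq m(a)^{7/8}$, since otherwise integration gives $m(\ell)^{1/8}>\ell/16$. For this $a$, both conclusions follow from \eqref{iso} applied to $\Om\cap\{d<a\}$.
\end{proof}

We will also use the following observation. Suppose that an open set is foliated by the connected level sets of a smooth function without critical points, and let $X$ be a unit normal to the leaves. The component $\nu^\top$ of $\nu$ tangent to the leaves satisfies
\begin{equation}\label{tilt}
|\nu^\top|^2\leq2(1-X\cdot\nu).
\end{equation}
If $\Om_j\to\Om$ and $\int_{\de\Om_j}|\nu^\top|\to0$ locally, then the derivatives of $1_\Om$ along the leaves vanish. Hence $\Om$ is, up to a null set, a union of leaves.

Next we describe the two local models. Put $U=\kappa y/x$, so that $E^{p,q}=\{U<1\}$.

\begin{lemma}\label{model}
Let $(p,q)$ be $(4,2)$ or $(1,5)$. There are $\eps_0>0$ and smooth functions
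$$\hat s:A=\{|U-1|<\eps_0\}\to\R,\qquad\hat\tau:E^{p,q}\to(0,\infty),$$
invariant under $O(p+1)\times O(q+1)$, homogeneous of degree three and without critical points, such that:
\begin{enumerate}
\item[(i)] $\hat s$ has the sign of $1-U$, and the level sets of $\hat s$ and $\hat\tau$ are connected minimal hypersurfaces;
\item[(ii)] on $A\cap E^{p,q}$ we have $\hat s=\hat\tau+\hat\tau^{4/3}y^{-1}B(\hat\tau^{1/3}/y)$, where $B$ is analytic near $0$;
\item[(iii)] $b:=B(0)$ is positive for $(p,q)=(4,2)$ and negative for $(p,q)=(1,5)$.
\end{enumerate}
\end{lemma}

This is proved in the appendix. The level sets of $\hat\tau$ are the Hardt-Simon leaves. Those of $\hat s$ form a second foliation, which is defined only near the cone but is smooth across it. By (ii), the unit field
$$\hat X=-\D\hat\tau/|\D\hat\tau|\ \text{ on }E^{p,q},\qquad\hat X=-\D\hat s/|\D\hat s|\ \text{ on }A\sm E^{p,q}$$
is $C^1$. By (i) it is divergence free.

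\begin{lemma}\label{bump}
There are $\gamma>0$ and a set $E^\sharp\supset E^{1,5}$, equal to $E^{1,5}$ outside a compact subset of $B_1$, with $P(E^\sharp;B_1)=P(E^{1,5};B_1)-\gamma$.
\end{lemma}

\begin{proof}
Write $E=E^{1,5}$ and scale a competitor $E'$ from Theorem \ref{simoes} into $B_1$. The calibration $\hat X$ gives $P(E\cap E';B_1)\geq P(E;B_1)$. Since
$$P(E\cup E';B_1)+P(E\cap E';B_1)\leq P(E;B_1)+P(E';B_1),$$
we may take $E^\sharp=E\cup E'$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We construct three metrics $g_0,g_1,g$ in turn, and denote their perimeters by $P_0,P_1,P$. All three agree near $\Sigma$.

Choose disjoint coordinate balls $B_5(o_i)\subset M$ for $0\leq i\leq k$. Attach the model $(p,q)=(4,2)$ to $o_0$ and the model $(1,5)$ to the other points. Choose an open set $\Om_*$ which equals the relevant $E^{p,q}$ in each of these balls, and whose boundary $\Sigma$ is smooth away from the $o_i$. Joining pieces by tubes, we arrange that
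$$K=\Sigma\sm\textstyle\bigcup_iB_1(o_i)$$
is connected. Fix a metric $h_0$ on $reg(\Sigma)$ which is the cone metric in each $B_4(o_i)$. Let $\mu$ be its volume measure and $\Lambda$ its total volume.

For the model at $o_i$ put
$$\beta_i=b\int_{C^{p,q}\cap\de B_1}|\D\hat s|^{-2}y^{-1}\,d\h^6.$$
By Lemma \ref{model}(iii), $\beta_0>0>\beta_1=\dots=\beta_k$. Given $\eta\in[0,1]$ we may therefore set $\lambda_1=\dots=\lambda_k=1$ and define $\lambda_0>0$ by
\begin{equation}\label{balance}
\textstyle\sum_i\lambda_i^{-7/3}\beta_i=\eta.
\end{equation}
In the ball about $o_i$ let $s=\lambda_i\hat s$. Extend the Euclidean vector fields $\D s/|\D s|^2$ from the balls $B_4(o_i)$ to a field transverse to all of $reg(\Sigma)$. Its flow gives collar coordinates $(z,s)$ about $\Sigma\sm\bigcup B_{1/2}(o_i)$, with $s>0$ in $\Om_*$. For $z\in B_3(o_i)$ the Euclidean metric reads
\begin{equation}\label{collar}
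N^2ds^2+h_s,\qquad\text{where $h_s$ has volume measure $\mu$ for every $s$,}
\end{equation}
because the level sets of $s$ are minimal. Extend $N>0$ and $h_s$ to the whole collar, with $h_0$ as prescribed, and multiply $h_s$ by a function so as to restore the volume condition in \eqref{collar}. Let $g_0$ be a metric on $M$ which equals \eqref{collar} on a thinner collar and is Euclidean on each $B_2(o_i)$.

All level sets of $s$ near $reg(\Sigma)$ are now minimal. So $\Sigma$ is minimal, of area $\Lambda$, and it is stable because $1/|\D s|$ is a positive Jacobi field on $reg(\Sigma)$.

We make these choices smoothly in $\eta\in[0,1]$. Constants denoted by $C,c,c_0,c_1$ or implicit in $O(\cdot)$ are then independent of $\eta$. Let $r$ be the $g_0$-distance to $\{o_0,\dots,o_k\}$.

\paragraph{Claim 1: A one-sided neighbourhood of $\Sigma$ in $\Om_*$ is foliated by smooth closed connected hypersurfaces $\Sigma_t$, $0<t<t_0$, of area $\Lambda-\frac37\eta t^{7/3}+O(t^{8/3})$.}

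By Lemma \ref{model}(ii) and the implicit function theorem, over $K\cap B_{7/4}(o_i)$ the hypersurface $\{\lambda_i\hat\tau=t\}$ is a graph
$$s=t+t^{4/3}w_i(t^{1/3},z),\qquad w_i\text{ smooth},\qquad w_i(0,z)=\lambda_i^{-1/3}b/y(z).$$
Cut off the $w_i$ between $r=3/2$ and $r=7/4$, and extend by zero to get a function $w$ over $K$. Define $\Sigma_t$ to be the graph of $u_t=t+t^{4/3}w(t^{1/3},\cdot)$ over $K$, completed by the leaves $\{\lambda_i\hat\tau=t\}$ near the $o_i$.

Since $\de_tu_t=1+O(t^{1/3})$, these hypersurfaces foliate when $t_0$ is small. Let $\tau$ be the function equal to $t$ on $\Sigma_t$, and put $\Om_t=\Om_*\sm\{0<\tau\leq t\}$. Over $K$ we use the coordinates $(z,t)\in K\times(0,t_0)$, which are uniformly bi-Lipschitz.

Put $X_0=-\D s/|\D s|$. Let $X=-\D\tau/|\D\tau|$ on $\{0<\tau<t_0\}$, and let $X=X_0$ where $s\leq0$. Then $X$ is $C^1$, equals $\hat X$ in $B_{5/4}(o_i)$, and equals the outer normal of $\Om_*$ on $reg(\Sigma)$.

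In the metric \eqref{collar}, the unit normal to a graph $s=u(z)$ pointing towards decreasing $s$ is $(N\D u-N^{-1}\de_s)/(1+N^2|\D u|^2)^{1/2}$, and the volume measure is $N\,ds\,d\mu$. Taking the divergence, we find on $K\times(0,t_0)$ that
\begin{equation}\label{div}
\dv X\,d\mathrm{vol}=\big(t^{4/3}\psi(z)+O(t^{5/3})\big)\,dt\,d\mu,\qquad\psi=\dv_{h_0}\big(N(\cdot,0)^2\D w(0,\cdot)\big).
\end{equation}
Everywhere else the leaves are minimal and $\dv X=0$. Near $\de K$ the function $w(0,\cdot)$ is homogeneous of degree $-1$ and $N=\lambda_i^{-1}|\D\hat s|^{-1}$. Thus, by \eqref{balance},
\begin{equation}\label{flux}
\int_K\psi\,d\mu=-\int_{\de K}N^2\de_rw(0,\cdot)=\sum_i\lambda_i^{-7/3}\beta_i=\eta.
\end{equation}
The divergence theorem on $\Om_*\sm\Om_t$ proves the claim. Here and below the points $o_i$ contribute nothing, since $|X|=1$ and small spheres have small area.

Decreasing $t_0$, we may assume that $|X-X_0|^2\leq1/2$ on $K\times(0,t_0)$. Every unit vector $\nu$ there satisfies $1-X_0\cdot\nu\leq|X-\nu|^2+|X-X_0|^2$, and hence
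\begin{equation}\label{half}
\tfrac12\leq X_0\cdot\nu+2(1-X\cdot\nu).
\end{equation}
From now on $\eta>0$. We choose $t_1=t_1(\eta)<\min\{\eta,t_0/2\}$ so small that
\begin{equation}\label{valley}
0<\Lambda-P_0(\Om_t)\leq\eta t^{7/3}\qquad\text{for }0<t\leq2t_1,
\end{equation}
and we put $F_-=\overline{\Om_{t_1}}$.

For small $\eps>0$, let $G(\eps)$ be the set of points with $-\eps^2<s<0$ which lie either in the collar or in some $B_1(o_i)\cap\{|U-1|<\eps\}$. Put
$$F_+=M\sm\big(\Om_*\cup reg(\Sigma)\cup G(\eps)\big).$$
This compact set meets $\overline{\Om_*}$ only at the $o_i$, and near each $o_i$ it is the closed cone $\{U\geq1+\eps\}$. We note that
\begin{equation}\label{hit}
\text{each level set of $s$ in $G(2\eps)$ is connected and meets the interior of $F_+$.}
\end{equation}
The same holds in the model cones, by homogeneity.

\paragraph{Claim 2: For a suitable $\eps$, independent of $\eta$, there is a metric $g_1$ equal to $g_0$ near the closure of $M\sm(F_+\cup F_-)$, and a sweepout from $\emptyset$ to $M$ whose $g_1$-perimeter is less than $\Lambda$ except at the slice $\Om_*$.}

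Starting from $\Om_*$, replace $E^{1,5}$ by $aE^\sharp$ in $B_1(o_1)$, with $a$ increasing from $0$ to $1$. By Lemma \ref{bump} the perimeter is $\Lambda-\gamma a^7$. Next add balls about all the $o_i$, with radius increasing from $0$ to a number $a_0$ so small that the perimeter stays below $\Lambda-\gamma/2$. Then flow for a short time along a vector field which points out of $\Om_*$ on $\Sigma\sm\bigcup B_{a_0/2}(o_i)$, keeping the perimeter below $\Lambda-\gamma/4$.

All these sets contain $\Om_*$, and the last one contains an open neighbourhood $O$ of $\overline{\Om_*}$. The choices can be made independently of $\eta$. Fix $\eps$ so small that $\overline{M\sm F_+}\subset O$.

Continue the path to $M$ by adding the sublevel sets of a Morse function. These slices have bounded $g_0$-perimeter, and their boundaries lie in $M\sm O$. In the other direction, pass from $\Om_*$ through the $\Om_t$ to $\Om_{2t_1}$, and then to $\emptyset$ by intersecting with sublevel sets of a Morse function.

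Let $g_1=\varphi^2g_0$, where $0<\varphi\leq1$ is smooth, equals one near the closure of $M\sm(F_+\cup F_-)$, and is a sufficiently small constant on $(M\sm O)\cup\overline{\Om_{2t_1}}$. With \eqref{valley} this proves the claim. The construction also shows that the perimeter is bounded away from $\Lambda$ outside any neighbourhood of the parameter of $\Om_*$.

\medskip
We turn to the lower bound. Volumes now refer to $g_1$, and $d$ is the $g_1$-distance to $F_+$. On $\Om_*$ the distance to $F_+$ is at least a fixed multiple of $r$ near the $o_i$, and $\tau\leq Cr^3$. Hence there is $c_0>0$ such that, for all small $\rho$,
\begin{equation}\label{zone}
\Om_*\cap\{d<c_0\rho\}\subset\{0<\tau<\rho^3/8\}.
\end{equation}
Put $\delta=(c_0/16)^8$. Choose $\ell_->0$ so that the $\ell_-$-neighbourhood of $F_-$ lies in $\Om_{t_1/2}$. Then choose $0<v<\min\{v_0,(\ell_-/16)^8,|M|/2\}$, where $v_0$ is the constant in \eqref{iso} for $g_1$.

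We measure how far a set lies below $\Sigma$ by its \emph{depth} $T(\Om)\geq0$, defined by
$$f_\Om(z)=\int_0^{t_1}1_{M\sm\Om}(z,t)\,t^{4/3}dt,\qquad T(\Om)^{7/3}=\frac{7}{3\mu(K)}\int_Kf_\Om\,d\mu.$$
Thus $T(\Om_t)=t$ for $t\leq t_1$. When $T(\Om)>0$ we put
$$\rho(\Om)=T(\Om)^{1/3},\qquad m(\Om)=|\Om\cap\{d<c_0\rho(\Om)\}|.$$
These quantities are continuous in $L^1$.

If $\Om$ contains $F_-$ and is disjoint from $F_+$, then $X$ is defined almost everywhere on $\de\Om$. The divergence theorem gives
\begin{equation}\label{cal}
P_1(\Om)=\Lambda+\Ex(\Om)-\int_{\Om_*\sm\Om}\dv X,\qquad\text{where}\quad\Ex(\Om)=\int_{\de\Om}(1-X\cdot\nu).
\end{equation}

\paragraph{Claim 3: Fix $\eta$. If $T(\Om_j)\to0$, $|\Om_j\cap F_+|\to0$, $|\Om_j\sd\Om_*|\leq v$ and $\limsup P_1(\Om_j)\leq\Lambda$, then $\Om_j\to\Om_*$.}

Any subsequential limit $\Om$ has depth zero, is disjoint from $F_+$, and satisfies $|\Om\sd\Om_*|\leq v$ and $P_1(\Om)\leq\Lambda$. Apply Lemma \ref{cut} to $M\sm\Om$, with the distance to $F_-$ and $\ell=\ell_-$. We obtain $\Om'\supset\Om\cup F_-$, still disjoint from $F_+$, with
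$$P_1(\Om')\leq\Lambda-|\Om'\sm\Om|^{7/8}.$$
Since $T(\Om')=0$, the last integral in the first formula of \eqref{cal} vanishes. So $\Om'=\Om$ and $\Ex(\Om)=0$.

It follows that $\Om$ is a union of leaves in $\{0<\tau<t_1\}$ and in $G(2\eps)$. It contains the former region because its depth is zero, and it misses the latter by \eqref{hit}. Therefore $\Om=\Om_*$.

\paragraph{Claim 4: For every sufficiently small $\eta$, sets of low perimeter near the leaves $\Sigma_t$ are trapped there.}

Precisely, there is $T_0>0$ such that if
\begin{equation}\label{hyp}
0<T\leq T_0,\qquad m\leq\delta\rho^8,\qquad|\Om\sd\Om_*|\leq v,\qquad P_1(\Om)\leq\Lambda+\eta\rho^7,
\end{equation}
where $T,\rho,m$ are those of $\Om$, then
\begin{equation}\label{concl}
m\leq\tfrac12\delta\rho^8,\qquad|\Om\sd\Om_*|\leq\tfrac12v,\qquad\Theta_T(\Om)\leq\tfrac14.
\end{equation}
Here $\Theta_T(\Om)$ is the mean of $1_\Om$ over $K\times(T/4,T/2)$ with respect to $d\mu\,dt$.

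The middle conclusion holds for small $T_0$ by Claim 3. If the claim is false, there are therefore $\eta_j\to0$ and sets $\Om=\Om_j$ satisfying the last three conditions of \eqref{hyp} and violating the first or third conclusion. We may take their depths $T=T_j>0$ as small as we please in terms of $\eta_j$. We drop the index $j$, and $o(\cdot)$ refers to $j\to\infty$. Note that $t_1\to0$.

\emph{Step 1: truncation.} Apply Lemma \ref{cut} to $\Om$ near $F_+$, with $\ell=c_0\rho$, and to its complement near $F_-$, with $\ell=\ell_-$. The two regions are disjoint by \eqref{zone}. We get a set $\Om'$ which contains a neighbourhood of $F_-$, misses a neighbourhood of $F_+$, and satisfies
\begin{equation}\label{gain}
P_1(\Om')\leq P_1(\Om)-|\Om\sd\Om'|^{7/8}.
\end{equation}
Put $f=f_{\Om'}$, let $\bar f$ be its mean on $K$, and let $\Ex=\Ex(\Om')$. The truncation removes volume at most $\delta\rho^8$, and adding volume decreases $f$. Hence $\bar f\leq C\rho^7$.

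\emph{Step 2: the excess is small.} Let $\Gamma=\de\Om'\cap(K\times(0,t_1))$. The field $X_0$ is tangent to the lines $z=\mathrm{const}$, and by \eqref{collar} its flux through a graph is the $\mu$-measure of the projection. Integrating by parts along these lines gives
$$\int_\Gamma\tau^{8/3}X_0\cdot\nu=\frac83\int_K\int_0^{t_1}1_{M\sm\Om'}\,t^{5/3}\,dt\,d\mu\leq Ct_1^{1/3}\rho^7.$$
By \eqref{half} it follows that $\int_\Gamma\tau^{8/3}\leq Ct_1^{1/3}(\rho^7+\Ex)$. Differentiation in $z$ at fixed $t$ is tangent to the leaves. So the Poincar\'e inequality on $K$, \eqref{tilt} and Cauchy-Schwarz give
\begin{equation}\label{poinc}
\|f-\bar f\|_{L^1(K)}\leq C\int_\Gamma\tau^{4/3}|\nu^\top|\leq Ct_1^{1/6}(\rho^7+\Ex).
\end{equation}
Now \eqref{div} and \eqref{flux} yield
$$\int_{\Om_*\sm\Om'}\dv X=\int_K\psi f\,d\mu+O(t_1^{1/3}\rho^7)\leq C\eta\rho^7+Ct_1^{1/6}(\rho^7+\Ex).$$
Combining this with \eqref{cal}, \eqref{gain} and \eqref{hyp}, we conclude that
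\begin{equation}\label{small}
\Ex=o(\rho^7),\qquad|\Om\sd\Om'|=o(\rho^8).
\end{equation}
In particular $\bar f=(\frac37+o(1))\rho^7$.

\emph{Step 3: the position of $\Om'$ over $K$.} For almost every $z$, the slice of $\Om'$ in $\{z\}\times(0,t_1)$ is either an interval $(h(z),t_1)$ or has a boundary point at which $X_0\cdot\nu<0$. By \eqref{half}, the second alternative occurs on a set of $\mu$-measure at most $4\Ex$. In the first alternative $f(z)=\frac37h(z)^{7/3}$. Thus \eqref{poinc} gives $h/T\to1$ in measure, and
\begin{equation}\label{outer}
\text{the mean of $1_{\Om'}$ over $K\times(0,T/2)$ tends to zero.}
\end{equation}
Since $|\Om\sd\Om'|=o(T)$, the third conclusion in \eqref{concl} holds for large $j$.

\emph{Step 4: the position of $\Om'$ near the singular points.} For $\rho\leq R\leq1/2$, let $\chi$ be a standard cut-off equal to one on $B_R(o_i)$ and supported in $B_{2R}(o_i)$. The field $\hat X$ is defined on $\Om'\cap B_1(o_i)$ and is divergence free, so
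\begin{equation}\label{growth}
P_1(\Om';B_R(o_i))\leq\Ex+\int_{\de\Om'}\chi\hat X\cdot\nu\leq CR^7.
\end{equation}
For larger $R$ the same bound follows from $P_1(\Om')\leq C$.

Fix a large $R_0$. Near $o_i$, the region $\{0<\tau<T/2,\ R_0\rho<r<5/4\}$ has coordinates $(t,r,\omega)$ with $\omega\in S^p\times S^q$. The coordinate field $\de_r$ is bounded and tangent to the leaves. Since $|\D\tau|$ is comparable to $r^2$, the volume measure is comparable to $r^4\,dt\,dr\,d\omega$. Let $\alpha(r)$ be the mean of $1_{\Om'}$ over $(t,\omega)$. Summing over dyadic annuli and using \eqref{tilt} and \eqref{growth}, the total variation of $\alpha$ is at most
$$\frac CT\int_{\de\Om'\cap\{R_0\rho<r<5/4\}}r^{-4}|\nu^\top|\leq\frac C{\rho^3}\sum_{l\geq0}(2^l\rho)^{-1/2}\Ex^{1/2}\leq C\Big(\frac{\Ex}{\rho^7}\Big)^{1/2}=o(1).$$
By \eqref{outer}, the mean of $\alpha$ on $(9/8,5/4)$ tends to zero. Hence $\alpha\to0$ in $L^\infty(R_0\rho,5/4)$.

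Dilate $\Om'$ about $o_i$ by $1/\rho$. By \eqref{growth} and \eqref{small}, a subsequence converges locally to a set which is a union of leaves on each side of the cone. It misses almost every leaf $\{\lambda_i\hat\tau=t\}$ with $t<1/2$, because $\alpha\to0$. It misses the complement of $E^{p,q}$ by \eqref{hit}. In view of \eqref{zone}, for every fixed $R$ we have
\begin{equation}\label{core}
|\Om'\cap\{d<c_0\rho\}\cap\{r\leq R\rho\}|=o(\rho^8).
\end{equation}

\emph{Step 5: the rest of $\{d<c_0\rho\}$.} In this step we use $g_0$, which agrees with $g_1$ on the part of $\Om'$ concerned. By homogeneity and compactness there is a small $c_1>0$ such that
$$B^a:=B_{c_1r(a)}(a)\subset G(2\eps)\qquad\text{for every }a\in\de F_+\sm\{o_0,\dots,o_k\}.$$
We have $|\Om'\cap B^a|=o(r(a)^8)$, uniformly over those $a$ with $r(a)\geq\rho$. Indeed, take any sequence of such points and rescale by $1/r(a)$. A subsequence of the ambient spaces converges either to a model cone or to a rescaling of $(M,g_0)$ with $\eta=0$. By \eqref{growth} and \eqref{small}, the limit of $\Om'$ in the limit of $G(2\eps)$ is a union of leaves. By \eqref{hit} it is empty.

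We may therefore apply Lemma \ref{cut} with the distance to $a$ and $\ell=c_1r(a)$. In the resulting ball $X$ is divergence free, so its flux through $\de\Om'$ is at most the area of the spherical slice of $\Om'$. Then \eqref{cut1} gives
$$|\Om'\cap\tfrac12B^a|^{7/8}\leq\int_{\de\Om'\cap B^a}(1-X\cdot\nu).$$
For a large fixed $R$, Vitali's lemma gives a cover of $\{0<d<c_0\rho\}\cap\{r\geq R\rho\}$ by balls $\frac12B^a$ with $r(a)\geq\rho$, such that the $B^a$ have bounded overlap. Summing,
$$|\Om'\cap\{d<c_0\rho\}\cap\{r\geq R\rho\}|\leq C\Ex^{8/7}=o(\rho^8).$$
Together with \eqref{core} and \eqref{small}, this shows that $m(\Om)=o(\rho^8)$. So the first conclusion in \eqref{concl} also holds for large $j$. This contradiction proves the claim.

\medskip
Fix $\eta<\delta/2$ for which Claim 4 holds. The claim remains true if $T_0$ is decreased, and we take $T_0<t_1$ as small as the next argument requires. Define the $L^1$-open set
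$$\Tu=\{\Om:\ 0<T(\Om)<T_0,\ \ m(\Om)<\delta\rho(\Om)^8,\ \ |\Om\sd\Om_*|<v\},$$
and write $\Theta=\Theta_{T_0}$. Choose a smooth function $\zeta$, compactly supported in $(0,T_0)$ and equal to one on $[T_0/4,T_0/2]$. For $L\geq1$ put
$$g=g_1+L^2\zeta(\tau)^2d\tau^2.$$
This is a smooth metric which equals $g_0$ near $\Sigma$, and $P\geq P_1$. The perimeters in Claim 2 are unchanged, since the only boundaries of that sweepout which meet the support of $\zeta(\tau)$ are level sets of $\tau$.

\paragraph{Claim 5: If $L$ is large, $\Theta(\Om)=\frac12$ and $P(\Om)\leq\Lambda+1/L$, then $\Om$ or $M\sm\Om$ belongs to $\Tu$.}

Since $\Tu$ is open, it suffices to prove the conclusion for any limit $\Om$ of such sets as $L\to\infty$. On the slab $S=\{T_0/4<\tau<T_0/2\}$, the $g$-area element of a hypersurface is $(1+L^2|\D\tau|^2|\nu^\top|^2)^{1/2}$ times its $g_1$-area element. So $\Om$ is a union of leaves in $S$. Moreover $P_1(\Om)\leq\Lambda$ and $\Theta(\Om)=\frac12$.

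Each leaf has area greater than $\Lambda/2$. Hence $\de\Om\cap S$ is the single leaf $\Sigma_t$ with $t=3T_0/8$. Passing to the complement if necessary, we may assume that $D=\Om\sd\Om_t$ is disjoint from $S$. By \eqref{valley},
$$P_1(D)=P_1(\Om)-P_1(\Om_t)\leq\eta t^{7/3}.$$
For small $T_0$, one of $D$ and $M\sm D$ therefore has volume at most $v_0$, and then at most $\eta^{8/7}t^{8/3}$ by \eqref{iso}. It must be $D$, because $|M\sm D|\geq|S|\geq ct$.

It follows that $T(\Om)^{7/3}=t^{7/3}+O(t^{8/3})$ and $|\Om\sd\Om_*|\leq Ct$. By \eqref{zone}, $\Om_t$ is disjoint from $\{d<c_0\rho(\Om)\}$. So $m(\Om)\leq|D|\leq\frac12\delta t^{8/3}<\delta\rho(\Om)^8$. Thus $\Om\in\Tu$, provided $T_0$ is small.

We fix such an $L$, and with it the metric $g$.

\paragraph{Claim 6: Let $0<T_1<T_0$. Every sweepout with $\sup P\leq\Lambda+\min\{1/L,\eta T_1^{7/3}\}$ has a slice which, up to complement, lies in $\Tu$ and has depth at most $T_1$.}

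Extend the sweepout to $\theta\in\R$ by $\Om(\theta+1)=M\sm\Om(\theta)$. Write $\Theta(\theta)=\Theta(\Om(\theta))$, so that $\Theta(\theta+1)=1-\Theta(\theta)$. The set $J=\{\theta:\Om(\theta)\in\Tu\}$ is open and $2$-periodic. Since $v<|M|/2$, the sets $J$ and $J+1$ have disjoint closures. By Claim 5, their union contains $\{\Theta=\frac12\}$.

Suppose that the claim fails. Then the depth exceeds $T_1$ on $J$, so \eqref{hyp} holds on $\overline J$. At a point of $\de J$, Claim 4 shows that the last two inequalities defining $\Tu$ remain strict. Hence the depth there equals $T_0$, and $\Theta\leq\frac14$ by \eqref{concl}. Likewise $\Theta\geq\frac34$ on $\de(J+1)$.

It follows that the open sets
$$I=J\cup\big(\{\Theta<\tfrac12\}\sm\overline{J+1}\big),\qquad I+1=(J+1)\cup\big(\{\Theta>\tfrac12\}\sm\overline J\big)$$
are disjoint and cover $\R$. As they are translates, neither is empty. This contradicts the connectedness of $\R$.

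\medskip
We can now finish the proof. Claim 2 gives $W\leq\Lambda$. Take any minimising sequence of sweepouts. Applying Claim 6 with $T_1\to0$, we find slices which, up to complement, lie in $\Tu$ and have depth tending to zero. Their volume in $F_+$ is at most $m$, so it also tends to zero. By Claim 3 these sets converge to $\Om_*$ in $L^1$. Lower semicontinuity gives $W\geq P(\Om_*)=\Lambda$.

Thus $W=\Lambda$, and the perimeters of these slices converge to $P(\Om_*)$. By Reshetnyak's continuity theorem, $L^1$ convergence together with convergence of perimeters implies varifold convergence of the boundaries. So $|\Sigma|$ lies in the critical set.

Finally, the sweepout of Claim 2 is optimal. Its perimeter approaches $\Lambda$ only as the slices approach $\Om_*$, so its critical set is $\{|\Sigma|\}$. \qed

\appendix

\section{The foliations of the two cones}

We prove Lemma \ref{model} by the reduction to a planar system used by Bombieri-De Giorgi-Giusti \cite{BDG69}. An invariant hypersurface $x=x(y)$ is minimal if and only if
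$$\frac{x''}{1+x'^2}+\frac{qx'}y-\frac px=0.$$
Let $U=\kappa y/x$ and $V=x'/\kappa$, and let a dot denote $y\frac d{dy}$. The equation is equivalent to
\begin{equation}\label{ode}
\dot U=U(1-UV),\qquad\dot V=(q+pV^2)(U-V).
\end{equation}
The cone is the equilibrium $(1,1)$. Since $p+q=6$, the linearisation there has eigenvalues $-3$ and $-4$, with eigenvectors $(1,2)$ and $(1,3)$.

By Poincar\'e's linearisation theorem \cite{A88}, an analytic vector field with negative, non-resonant eigenvalues is analytically conjugate to its linear part. So there are analytic coordinates $(\xi_1,\xi_2)$ near $(1,1)$ with
\begin{equation}\label{lin}
\begin{gathered}
\dot\xi_1=-3\xi_1,\qquad\dot\xi_2=-4\xi_2,\\
1-U=\Psi(\xi_1,\xi_2)=\xi_1+\xi_2+O(|\xi|^2),\qquad1-V=2\xi_1+3\xi_2+O(|\xi|^2).
\end{gathered}
\end{equation}

\paragraph{The function $\hat s$.}
For $U$ near $1$ define $\hat s$ by $\Psi(\hat s/y^3,0)=1-U$. It is smooth and homogeneous of degree three, has the sign of $1-U$, and has no critical points. Its level sets correspond to the solutions $\xi_1=\mathrm{const}\cdot y^{-3}$, $\xi_2=0$, so they are minimal.

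\paragraph{The complete leaf.}
The origin is a saddle of \eqref{ode}, with eigenvalues $1$ and $-q$. Its unstable manifold is the graph of an odd analytic function. It gives a smooth minimal hypersurface $H$ with $x(0)=1$ and $x'(0)=0$. Substituting a power series into \eqref{ode}, we find
\begin{equation}\label{start}
V=\tfrac56U+O(U^3)\ \text{ for }(1,5),\qquad V=\tfrac23U+\tfrac{28}{135}U^3+O(U^5)\ \text{ for }(4,2).
\end{equation}
For a function $Q(U)$ put
$$\mathcal R[Q]=UQ'(1-UQ)-(q+pQ^2)(U-Q),$$
so that $(V-Q(U))^{\textstyle\cdot}=-\mathcal R[Q]$ wherever $V=Q(U)$. We use the two barriers
$$Q_1=\frac{2U}{3-U^2}=\tfrac23U+\tfrac{30}{135}U^3+O(U^5),\qquad Q_2=\frac{4U}{7-3U^2}.$$
Both equal $1$ at $U=1$, with slopes $2$ and $5/2$ respectively. Direct computation gives
\begin{align*}
\mathcal R[Q_1]&=\frac{U(1-U^2)^2(18-9q+qU^2)}{(3-U^2)^3},\\
\mathcal R[Q_2]&=-\frac{2U(1-U^2)(49-72U^2+27U^4)}{(7-3U^2)^3}\qquad\text{for }(p,q)=(4,2).
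\end{align*}
On $0<U<1$, the first expression is negative for $q=5$ and positive for $q=2$, and the second is negative. Also $\dot V=0<\dot U$ on the segment $0<V=U<1$. With \eqref{start}, this shows that the orbit of $H$ is trapped in
\begin{equation}\label{trap}
Q_1(U)<V<U\ \text{ for }(1,5),\qquad Q_2(U)<V<Q_1(U)\ \text{ for }(4,2).
\end{equation}
In both regions $UV<1$. So $U$ increases strictly from $0$ to $1$, and the orbit tends to $(1,1)$ as $y\to\infty$. Thus $H$ meets every ray of $E^{p,q}$ exactly once, and transversally. Its dilates foliate $E^{p,q}$.

By \eqref{trap}, $\limsup(1-V)/(1-U)\leq5/2<3$ along the orbit, so $\xi_1$ does not vanish on it. Since $U<1$, for large $y$ we have
$$\xi_1=ay^{-3},\qquad\xi_2=b\,a^{4/3}y^{-4},\qquad\text{for some }a>0,\ b\in\R.$$
Let $\hat\tau$ be the function on $E^{p,q}$ which is homogeneous of degree three and equals $a$ on $H$. Near the cone,
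$$\Psi(\hat s/y^3,0)=1-U=\Psi\big(\hat\tau/y^3,\ b\,\hat\tau^{4/3}/y^4\big).$$
Solving for $\hat s/y^3$ as an analytic function of $\hat\tau^{1/3}/y$ proves (ii), with $B(0)=b$. Each non-zero level set of $\hat s$ or $\hat\tau$ is a radial graph over a connected subset of the sphere, and $\{\hat s=0\}$ is the regular part of the cone. This completes (i).

\paragraph{The sign of $b$.}
Let $e=V-Q_1(U)$ along the orbit of $H$. By \eqref{lin} and $Q_1'(1)=2$,
$$e=-\xi_2+O(y^{-6}),\qquad\text{so}\qquad y^4e\to-b\,a^{4/3}.$$
On the other hand \eqref{ode} gives
$$\dot e=\big(-4+O(y^{-3})\big)e-\mathcal R[Q_1].$$
So there is a positive integrating factor $\Phi$, with $\Phi/y^4\to1$, such that $(\Phi e)^{\textstyle\cdot}=-\Phi\,\mathcal R[Q_1]$.

For $(p,q)=(1,5)$ the function $\Phi e$ is positive by \eqref{trap}, and it is increasing. Its limit is therefore positive, and $b<0$. For $(p,q)=(4,2)$ it is negative and decreasing, so $b>0$. This proves (iii). \qed

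\end{document}
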